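\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\labelenumi}{\alph{enumi})}

\title{The stability domain in the space of jets is not a Borel set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We study the stability of a stationary point of a smooth vector field on $\R^n$ in terms of its $k$-jet. A jet is stable, or unstable, if every vector field with this jet is. Arnol'd proved in 1970 that the stable jets do not form a semi-algebraic set. He expected this set to be pathological at the level of set theory, for instance dense together with its complement on an algebraic family of jets. We confirm this for all $n\ge4$ and all large $k$ by constructing a line on which asymptotically stable jets and unstable jets are both dense. We then determine how far the pathology goes: a subset of $\R$ is the set of stable jets on some line if and only if it is coanalytic. The same holds for unstable jets and for asymptotically stable jets. In particular none of these sets of jets is Borel. The proof uses a polynomial vector field whose return map measures the higher order terms and compares them with data stored in six real coefficients.
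\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Setting}
Let $X$ be the germ of a $C^\infty$ vector field on $\R^n$ with a stationary point at the origin. We wish to know to what extent a Taylor polynomial of $X$ decides the stability of this point.

Let $J^k$ be the vector space of $k$-jets of such germs, identified with polynomial vector fields of degree at most $k$. We distinguish four subsets.
\begin{center}
\begin{tabular}{l|l}
set & every germ with this $k$-jet is\\\hline
$\Sigma^s$ & Lyapunov stable\\
$\Sigma^u$ & Lyapunov unstable\\
$\Sigma^a$ & asymptotically stable\\
$\Sigma^{na}$ & not asymptotically stable
\end{tabular}
\end{center}
The set $\Sigma^s$ is the \emph{stability domain}. Jets in $\Sigma^s$ and $\Sigma^u$ are called \emph{stable} and \emph{unstable}, and the remaining jets are \emph{neutral}.

For $k=1$ the stability domain consists of the matrices with spectrum in the open left half plane. It is semi-algebraic, and the singularities of its boundary can be studied with versal unfoldings, see \cite{arn3,lev}. For larger $k$ this structure is lost. Arnol'd \cite{arn2} showed that the partition into stable, unstable and neutral jets is not semi-algebraic. Khazin and Shnol' \cite{ks} found this phenomenon already in low codimension. Il'yashenko \cite{ily1} showed that there is no analytic criterion either, and Medvedeva \cite{med} proved this for $n=2$.

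\subsection{Motivation and main questions}
These results exclude certain descriptions of the stability domain, but they do not tell us which sets do occur. In his discussion of local problems, see \cite{arn1,arn2} and \cite[\S37]{arn3}, Arnol'd suggested that the boundary of stability may be pathological in the sense of set theory. As an example he proposed that, on an algebraic submanifold of some $J^k$, the stable jets and their complement could both be everywhere dense.

His related conjecture on algorithms has recently been settled. Korda \cite{kor} proved that Lyapunov stability of homogeneous polynomial vector fields with rational coefficients is undecidable. Shevchenko, Liu and Liu \cite{sll} did the same for asymptotic stability. Both results concern the stability of an individual vector field, which is a Borel condition on its coefficients. For a jet there is a further quantifier, over all higher order terms. As far as we know the following questions have remained open.
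\begin{itemize}\itemsep0pt
\item[1.] Can the stable jets be dense together with their complement on an algebraic family?
\item[2.] Is the stability domain a Borel set?
\item[3.] Which subsets of a line in $J^k$ are cut out by the stability domain?
\end{itemize}
We answer all three for $n\ge4$ and large $k$.

\subsection{Organization}
The results are stated in section \ref{sec:res}. Section \ref{sec:meth} outlines the method and proves two lemmas which involve no dynamics. The polynomial vector fields are constructed in section \ref{sec:fam}. In section \ref{sec:ret} we compute their return map in the presence of arbitrary higher order terms. The theorems are proved in section \ref{sec:stab}.

\section{Statement of results}\label{sec:res}
A \emph{line} in $J^k$ is a non-constant affine map $t\mapsto X_t$, $t\in\R$. The \emph{trace} of $\Sigma\subset J^k$ on this line is $\{t\mid X_t\in\Sigma\}$. There is an absolute constant $k_*$ such that all statements in this section hold for every $n\ge4$ and every $k\ge k_*$.

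The first theorem confirms Arnol'd's expectation for both notions of stability at once.

\begin{theorem}\label{thm:dense}
There is a line in $J^k$ such that $X_t\in\Sigma^a$ for all $t\in\frac23+\Z[\frac12]$ and $X_t\in\Sigma^u$ for all $t\in\frac13+\Z[\frac12]$.
\end{theorem}

A subset of a Polish space is \emph{analytic}, in the sense of descriptive set theory, if it is a continuous image of a Borel subset of a Polish space. It is \emph{coanalytic} if its complement is analytic. Every Borel set is coanalytic, and by a theorem of Suslin some coanalytic subsets of $\R$ are not Borel, see \cite[\S14]{kec}. Our main result says that the traces can be prescribed in this class.

\begin{theorem}\label{thm:main}
Let $G\subset\R$ be a $G_\delta$ set, and let $S\subset G$ and $U\subset\R\setminus G$ be coanalytic.
\begin{enumerate}\itemsep0pt
\item There is a line in $J^k$ on which $\Sigma^s$ has trace $S$ and $\Sigma^u$ has trace $U$.
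\item There is a line in $J^k$ on which $\Sigma^{na}$ has trace $S$ and $\Sigma^a$ has trace $U$.
\end{enumerate}
For $t\notin U$, the germ showing that $X_t\notin\Sigma^u$, respectively $X_t\notin\Sigma^a$, can be taken polynomial.
\end{theorem}

No larger class of sets occurs, so we obtain a characterization.

\begin{corollary}\label{cor:char}
Let $\Sigma$ be any of $\Sigma^s,\Sigma^u,\Sigma^a,\Sigma^{na}$. A subset of $\R$ is the trace of $\Sigma$ on some line in $J^k$ if and only if it is coanalytic. Neither $\Sigma$ nor the set of neutral jets is a Borel set.
\end{corollary}

Thus stable jets cannot be recognized by any countable combination of equations and inequalities between Borel functions of the Taylor coefficients.

\begin{remark}
One may define the four sets using real analytic or polynomial germs instead of smooth ones. Theorem \ref{thm:dense} then remains true. By the last sentence of theorem \ref{thm:main}, every coanalytic set is still a trace of $\Sigma^u$ and of $\Sigma^a$, so these sets are still not Borel. Our proof of the corresponding statement for $\Sigma^s$ and $\Sigma^{na}$ needs smooth germs.
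\end{remark}

\begin{remark}
Consider the statement that on every line the stable jets are countable or contain a perfect set. By corollary \ref{cor:char} this is the perfect set property for coanalytic sets. It is therefore false under G\"odel's axiom of constructibility, and true if a measurable cardinal exists, see \cite[Ch.~25]{jec}.
\end{remark}

\begin{remark}
Our lines consist of very degenerate jets, and we have not tried to make $k_*$ small. We make no claim for $n=2$ or $n=3$.
\end{remark}

\section{Methods}\label{sec:meth}

\subsection{Outline of the construction}\label{sec:outline}
We write points of $\R^n$ as $(z,w)\in\R^2\times\R^{n-2}$. For $z\ne0$ let $\tau$ be the polar angle of $z$ and put
\[
s=\tan\tau=z_2/z_1,\qquad u=|z|^2,\qquad h=-\log u,\qquad \sigma=s^2+u,\qquad x=w/u^{13}.
\]
Orbits will turn around $z=0$, and in each half turn $s$ runs from $-\infty$ to $\infty$. We measure how close an orbit is to the origin by the large quantity $H$, or by the small quantity $\eps>0$, where
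\begin{equation}\label{eq:H}
H(s,u)=-\log u+\frac1\sigma-\arctan s=\frac1{\eps^2}-2\log\eps .
\end{equation}
On a level curve of $H$ we have $|z|=\eps$ at $s=0$, whereas $|z|$ is exponentially small in $1/\eps^2$ for $|s|\ge1$. We call this excursion a \emph{burst}.

During the burst the higher order terms displace $x_1$ by an amount $g(\eps)$, where $g$ is smooth at $0$. For $|s|\ge1$ their effect on such a curve is exponentially small. There a polynomial vector field of fixed degree can examine $g$ to any order. The outcome decides whether the orbit moves slightly inward or far outward, see table \ref{tab:stages}.

\begin{table}[htbp]
\begin{center}
\begin{tabular}{l|l|l}
place & stage & effect\\\hline
$s=0$ & burst & the higher order terms write $g(\eps)$ into $x_1$\\
$s=1$ & pulses & a function $\Phi$ of $z_1$ and $t$ is added to $(x_1,x_2)$\\
$1<s<2$ & gate & the orbit moves outward if a function $F(x)$ vanishes\\
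$s=2$ & reset & $x$ is returned to $0$
\end{tabular}
\end{center}
\caption{\textit{The stages of a half turn.}\label{tab:stages}}
\end{table}

Several ingredients are known. Exponentially flat transitions are familiar from planar polycycles \cite{ily2}. Storing a sequence in one real frequency is a device from the theory of universal differential equations \cite{bos,bp}. Letting a flow execute maps in successive phases of a clock goes back to Branicky \cite{bra}. A clock and a reset, which controls arbitrary initial values, also appear in \cite{kor}.

\subsection{Storing sequences in frequencies}\label{sec:store}
Let $Q_i=2^{4^i}$ and $a=\sum_{i\ge1}1/Q_i$. Since $H(1,1/(2T^2))=2\log T+O(1)$, we can choose a subsequence $T_1<T_2<\cdots$ of the $Q_i$ such that the numbers $H_j=H(1,1/(2T_j^2))$ satisfy
\begin{equation}\label{eq:levels}
\tfrac14H_j\le\log H_{j+1}\le\tfrac14H_j+2 .
\end{equation}
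Let $\eps_j$ correspond to $H_j$ by \eqref{eq:H}. Taking $T_1$ large we have $\eps_{j+1}\le\eps_j/10$. These sequences are now fixed.

By \emph{data} we mean a sign $\iota=\pm1$ and five sequences $(y_{\nu j})_{j\ge1}$, $\nu=1,\dots,5$, in $[-1,1]$. They define functions
\[
E_j(t,x_1)=(x_1-y_{1j})^2+y_{2j}t^2+y_{3j}t+y_{4j}+y_{5j}\sin(2\pi tT_j).
\]
For any sequence $(y_i)$ in $[-1,1]$ there is a real $\beta$ with $\sin(2\pi\beta Q_i)=y_i+O(Q_i^{-3})$. Indeed, take $\beta=\sum b_i/Q_i$ and choose $b_i\in[0,1)$ successively so that the $i$-th partial sum gives equality.

Hence there are six functions $S_\nu(T)=\sin(2\pi\beta_\nu T)$ with the following properties. For $\nu=1,\dots,5$ we have $S_\nu(T_j)=y_{\nu j}+O(T_j^{-3})$. Up to $O(Q_i^{-3})$, the value $S_0(Q_i)$ is $1$ if $Q_i$ is one of the $T_j$, and $0$ otherwise. Define
\begin{align*}
\Lambda&=T^{20}\big(\sin^2\pi T+\sin^2\pi(aT-T^{-3})\big)+T^2(1-S_0)\ \ge\ 0,\\
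\Phi_1&=-S_1,\\
\Phi_2&=-1-\Lambda+\iota\big(2S_2T^4(1-\cos(t/T^2))+S_3t+S_4+S_5\sin(2\pi tT)\big),
\end{align*}
and
\[
F(x)=1+x_2+\iota x_1^2,\qquad F_0(x_1,T)=1+\Phi_2+\iota(x_1+\Phi_1)^2 .
\]

\begin{lemma}\label{lem:store}
Fix $t$, and let $|x_1|\le1$ and $|T|$ be large.
\begin{enumerate}\itemsep0pt
\item If $|T-T_j|>T_j^{-9}$ for all $j$, then $F_0(x_1,T)\le-2$.
\item If $|T-T_j|\le T_j^{-9}$, then $F_0(x_1,T)=\iota E_j(t,x_1)-\Lambda(T)+O(1/T_j)$. Moreover $\Lambda(T_j)=O(1/T_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part b) follows from the definitions, because $aQ_i-Q_i^{-3}$ is within $O(Q_i^{-15})$ of an integer.

For a) note that $F_0=O(1)-\Lambda$, so we may suppose that $\Lambda(T)<|T|$. Then $|T|$ is within $O(|T|^{-19/2})$ of an integer $N$, and $aN-N^{-3}$ is within $O(N^{-9})$ of an integer $l$. Let $Q=Q_i\le N<Q^4$ and write $a=p/Q+Q^{-4}+O(Q^{-16})$ with $p\in\Z$. The integer $m=N(pQ^3+1)-lQ^4$ satisfies
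\[
m=Q^4/N^3+O(Q^{-5}),\qquad m\equiv N\pmod{Q^3}.
\]
If $N\ge Q^2$ then $m=0$. As $pQ^3+1$ is odd, $Q^4$ then divides $N$, which is impossible. So $N<Q^2$, and $0\le m\le Q$ gives $N=m=Q$.

Finally $1-S_0(T)<1/|T|$ forces $T>0$ and $Q=T_j$ for some $j$. Hence $|T-T_j|\le T_j^{-9}$, contrary to the hypothesis.
\end{proof}

\subsection{Testing Taylor series}\label{sec:test}
In this section $g$ denotes the germ of a smooth function at $0\in\R$ with $g(0)=0$.

\begin{definition}
For given data, $g$ is \emph{caught at} $t$ if $E_j(t,g(\eps_j))\le-e^{-1/\eps_j}$ for infinitely many $j$. It is \emph{free at} $t$ if $E_j(t,g(\eps_j))\ge e^{-1/\eps_j}$ for all large $j$.
\end{definition}

\begin{lemma}\label{lem:test}
Let $G,S,U$ be as in theorem \ref{thm:main} and let $m_0\ge2$. There are sequences $(y_{\nu j})$ with the following properties.
\begin{enumerate}\itemsep0pt
\item If $t\in S$, every $g$ is caught at $t$.
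\item If $t\in U$, every $g$ is free at $t$.
\item If $t\notin S$, some $g=O(\eps^{m_0})$ is free at $t$.
\item If $t\notin U$, there is $y\in\R$ such that every $g=y\eps^{m_0}+O(\eps^{m_0+1})$ is caught at $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Representing the sets.} We use two standard descriptions of an analytic subset of $\R$, see \cite[\S14 and 25.7]{kec}. It is the projection of a closed subset of $\R\times\mathbb N^{\mathbb N}$. It is also of the form $\bigcup_{\alpha\in\mathbb N^{\mathbb N}}\bigcap_mA_{\alpha|m}$ with closed sets $A_{\alpha|m}$, where $\alpha|m=(\alpha_1,\dots,\alpha_m)$.

Identify $\mathbb N^{\mathbb N}$ with the negative irrationals. Then $\R\setminus U$ is the projection to the first factor of $\bigcap\Omega_i$, for decreasing open sets $\Omega_i\subset\R\times(-\infty,0)$. Likewise write $G=\bigcap G_i$ with decreasing open sets $G_i$.

Call a finite or infinite sequence $\omega$ \emph{admissible} if $\omega_i=0$ for $i<m_0$ and $\omega_i$ is a positive integer for $i\ge m_0$. After shifting indices we have closed sets $A_\omega$, one for each admissible word, with the following property: $t\notin S$ if and only if there is an infinite admissible $\alpha$ with $t\in A_{\alpha|m}$ for all $m\ge1$. For an admissible word $\omega$, possibly empty, the set
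\[
O_\omega=\R^2\setminus\bigcup_{y:\ \omega y\text{ admissible}}A_{\omega y}\times\{y\}
\]
is open.

\textbf{The tests.} For a disc $\Delta$ let $c\Delta$ be the concentric disc with $c$ times its radius. For each open $O\subset\R^2$ fix a countable cover $\mathcal W(O)$ by closed discs $\Delta$, such that the discs $5\Delta$ lie in $O$ and each point belongs to only finitely many of them. A Whitney decomposition provides such a cover. For each $i\ge1$ we list the following pairs $(\omega,\Delta)$, called \emph{tests}, keeping repetitions.
\begin{itemize}\itemsep0pt
\item[I.] $\omega$ is one of the first $i$ admissible words in a fixed enumeration, and $\Delta\in\mathcal W(O_\omega\cap(G_i\times\R))$.
\item[II.] $\omega$ consists of $m_0-1$ zeros, and $\Delta\in\mathcal W(\Omega_i)$.
\end{itemize}
A test has \emph{order} $m$ if $\omega$ has length $m-1$. Let $\Delta$ have centre $(t_0,y_0)$ and radius $\varrho$. Assign distinct indices $j$ to the tests, so large that $\eps=\eps_j$ satisfies
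\begin{equation}\label{eq:deep}
\textstyle\sum_l|\omega_l|+|t_0|+|y_0|+8\varrho+1/\varrho\le\eps^{-1/2},\qquad e^{-1/\eps}\le\varrho^2\eps^{2m}.
\end{equation}
For this $j$ take $y_{5j}=0$ and choose $y_{1j},\dots,y_{4j}$ such that
\[
E_j(t,g(\eps))=\eps^{2m}\big(|p-(t_0,y_0)|^2-9\varrho^2\big),\qquad
p=\Big(t,\ \eps^{-m}\big(g(\eps)-\textstyle\sum_l\omega_l\eps^l\big)\Big).
\]
By \eqref{eq:deep} these coefficients lie in $[-1,1]$. For unassigned $j$ take $E_j=x_1^2+1$.

We say that $g$ \emph{hits} the test if $p$ is in the interior of $4\Delta$. If $g$ hits only finitely many tests, it is free. If $p\in2\Delta$ for infinitely many tests, it is caught.

\textbf{Tests of fixed order.} Fix $t$, $m$ and $g$, and let $\sum\alpha_l\eps^l$ be the Taylor series of $g$. We claim that for all but finitely many tests of order $m$
\begin{equation}\label{eq:ideal}
\begin{aligned}
g\text{ hits the test}\ &\Longrightarrow\ \omega=\alpha|(m-1)\text{ and }(t,\alpha_m)\in5\Delta,\\
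\omega=\alpha|(m-1)\text{ and }(t,\alpha_m)\in\Delta\ &\Longrightarrow\ p\in2\Delta .
\end{aligned}
\end{equation}
Suppose that $\omega$ and $\alpha$ first differ at the place $l<m$. By \eqref{eq:deep} a hit implies $|\alpha_l-\omega_l|\le\eps^{1/2}+O(\eps)$, with a constant depending only on $g$ and $m$. This is impossible for small $\eps$, since $\omega_l$ is an integer different from $\alpha_l$. If instead $\omega=\alpha|(m-1)$, then $p=(t,\alpha_m+O(\eps))$, while $\varrho\ge\eps^{1/2}$. This proves \eqref{eq:ideal}.

\textbf{Verification.} a) Since $t\in S$, there is a least $m\ge1$ such that $\alpha|m$ is not admissible or $t\notin A_{\alpha|m}$. Then $\omega=\alpha|(m-1)$ is admissible and $(t,\alpha_m)\in O_\omega\cap(G_i\times\R)$ for all $i$. So $g$ is caught, by \eqref{eq:ideal}.

b) We have $t\notin G_i$ for large $i$, and the tests of type I with such $i$ are never hit. The other tests have bounded order. Those of type I come from finitely many covers, and $(t,\alpha_{m_0})$ lies in only finitely many $\Omega_i$. By \eqref{eq:ideal} only finitely many tests are hit.

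c) Take an admissible $\alpha$ with $t\in A_{\alpha|m}$ for all $m$. By Borel's lemma some $g_0$ has Taylor series $\sum\alpha_l\eps^l$. We have $(t,\alpha_m)\notin O_{\alpha|(m-1)}$ and $\alpha_{m_0}>0$, so $g_0$ hits only finitely many tests of each order.

Put $\eta_j=8\varrho\eps_j^m\le\eps_j^{m-1/2}$ if $j$ is the index of a test which is hit, and $\eta_j=0$ otherwise. Then $\eta_j$ decreases faster than every power of $\eps_j$. A sum of rescaled bump functions gives a flat smooth function with value $\eta_j$ at $\eps_j$. Adding it to $g_0$ moves $p$ out of $4\Delta$ in each test that was hit, and leaves the other tests unchanged.

d) Take $y$ with $(t,y)\in\bigcap\Omega_i$ and apply \eqref{eq:ideal} to the tests of type II.
\end{proof}

\section{The family of vector fields}\label{sec:fam}

\subsection{A rational model}
Fix data. Expanding the sines and cosines we write
\[
\Phi_1+i\Phi_2=\sum_{l=1}^Ld_l\,e^{i\varphi_l}.
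\]
Here $d_l$ is a complex and $\varphi_l$ a real Laurent polynomial in $T$, with exponents in $[-20,20]$ and coefficients affine in $t$. The number $L$ does not depend on the data.

Put $\xi=x_1+ix_2$ and $R=3L+1$. We define vector fields $V_1,\dots,V_R$ acting on $(x_1,x_2)$. The first is $-T^2x_2\,\partial/\partial x_2$. It is followed, for each $l$, by the three fields
\[
\dot\xi=-i\varphi_l\xi,\qquad\dot\xi=d_l,\qquad\dot\xi=i\varphi_l\xi .
\]
The forward flows of these fields do not increase distances. The composition of their time one maps is
\begin{equation}\label{eq:comp}
(x_1,x_2)\mapsto(x_1+\Phi_1,\ e^{-T^2}x_2+\Phi_2).
\end{equation}
In the coefficients of $V_i$ we now replace positive powers of $T$ by powers of $z_1/u$, and powers of $1/T$ by powers of $2z_1$. The coefficients are then $O(u^{-10})$. At $s=1$ this amounts to setting $T=1/(2z_1)$, so that $u=1/(2T^2)$.

Let $M$ be an even integer, to be chosen later. Put $c_0=2$ and $c_i=1+(2i-1)u^{50}$ for $1\le i\le R$, and
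\[
\kappa_i=\frac1\pi\,\frac{u^{150}}{(s-c_i)^2+u^{300}},\quad
\mu=\Big(\frac{2s^2}{1+s^2}\Big)^M,\quad
\Gamma=\frac{u^{20}}{F(x)^2+u^{20}},\quad
f=\frac{2s+\sigma^2/(1+s^2)}{u+\sigma^2}.
\]
With a prime denoting $d/ds$, the model is
\begin{equation}\label{eq:model}
h'=f+\Gamma\,\frac{s-2}{(s-2)^4+u},\qquad
x'=\mu\sum_{i=1}^R\kappa_iV_i(x)-\frac{\kappa_0}u\,x .
\end{equation}
The function $f$ is chosen such that along any curve
\begin{equation}\label{eq:Hprime}
H'=(1+u/\sigma^2)(h'-f).
\end{equation}
Note that $u/\sigma^2\le1/u$.

\subsection{The polynomial family and its perturbations}
After multiplication by $ds/d\tau=1+s^2$ the right hand sides of \eqref{eq:model} are regular at $s=\infty$. With $\dot\tau=1$ they define a rational vector field $W=W_0+\mu W_1$ in $(z,w)$, regular for $z\neq0$. Here $W_0$ and $W_1$ do not depend on $M$. A common denominator of $W_0$ and $W_1$ is the polynomial
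\[
D=u^{n_0}\cdot z_1^4(u+\sigma^2)\cdot z_1^4\big((s-2)^4+u\big)\cdot u^{52}(F^2+u^{20})\cdot\prod_{i=0}^Rz_1^2\big((s-c_i)^2+u^{300}\big),
\]
for a suitable absolute constant $n_0$. For small $u$ each factor is bounded below by a power of $u$, so $D\ge u^{n_1}$ for an absolute constant $n_1$. We define
\begin{equation}\label{eq:X}
X_t=u^MD\,W-|w|^Mw\,\frac{\partial}{\partial w}.
\end{equation}
Since $u^M\mu=(2z_2^2)^M$, this field is polynomial and its first term is $O(|z|^{2M})$. It is affine in $t$. It is not constant in $t$, because some $V_i$ depend on $t$ and the $\kappa_i$ have distinct complex poles in $s$.

We first choose a large integer $K$, exceeding the degrees of $DW_0$ and $DW_1$. Then we choose a large even $M>K$ and put
\[
k=2M+K,\qquad m_0=2M .
\]
Thus $X_t$ is a line in $J^k$. The lower bounds on $K$ and $M$ needed below depend neither on $n$ nor on the data. Letting $K$ take four consecutive values we obtain every sufficiently large $k$.

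From now on we fix $t$ and a smooth vector field $Y$ with zero $k$-jet, and we study $X_t+Y$. Constants $c,C>0$ and the symbols $O$ and $o$ may depend on $M$, the data, $t$ and $Y$.

\begin{lemma}\label{lem:cone}
In a small ball around the origin the following holds.
\begin{enumerate}\itemsep0pt
\item The cone $|w|\le|z|$ is forward invariant. Outside it, $|z|^2+|w|^2$ has derivative at most $-|w|^{M+2}$.
\item In the cone, $\tau$ increases along non-stationary orbits. They satisfy \eqref{eq:model} with errors $O(u^{50})/(1+s^2)$ and an extra term $-\lambda x$ in $x'$, where $\lambda\ge0$. Where $|w|\le u^2$, this term can be included in the error.
\item Every non-stationary orbit starting in the cone close enough to the origin makes a full turn. The maximum of $u$ on this turn tends to $0$ with the initial value of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|w|\ge|z|$ the last term of \eqref{eq:X} has size $|w|^{M+1}$, and the rest of $X_t+Y$ is $O(|w|^{2M})$. This gives a).

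For b) divide $X_t+Y$ by $u^MD$ and use the coordinates $(\tau,h,x)$. In the cone $|x|\le u^{-13}$. The components of $W$ are $O(u^{-200})$, and those coming from $Y$ are $O(u^{K/2-n_1-13})$. The last term of \eqref{eq:X} becomes $-\lambda_0x\,\partial/\partial x$ with $0\le\lambda_0\le|w|^Mu^{-M-n_1}$. Dividing by the $\tau$-component gives b) for large $K$ and $M$.

For c) we use $0\le\Gamma\le1$. The derivative $du/d\tau$ is bounded. At angular distance at least $\delta$ from the directions $s=0$ and $s=2$ it is at most $C_\delta u$ in absolute value. Taking first $\delta$ and then the initial value small, we see that $u$ stays small on a bounded interval of $\tau$. Moreover $dh/d\tau$ is bounded above on a left neighborhood of each value of $\tau$, because the singular terms of \eqref{eq:model} are negative to the left of $s=0$ and $s=2$. So $u$ cannot tend to $0$ at a finite value of $\tau$.
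\end{proof}

If $|s-c_i|\ge\frac12u^{50}$ then $\kappa_i=O(u^{50})/(1+s^2)$. Therefore
\begin{equation}\label{eq:idle}
x'=\frac{O(u^{30})}{1+s^2}\qquad\text{if } |x|=O(u^{-10})\text{ and }|s-c_i|\ge\tfrac12u^{50}\text{ for }i=0,\dots,R.
\end{equation}

\section{The return map}\label{sec:ret}
A \emph{state} is a point of one of the two sections
\[
\cP^\pm=\{s=3,\ |x|\le u,\ \pm z_1>0\}.
\]
Its \emph{level} is $\ell=H(3,u)$. We only consider states of large level, and follow their orbits for half a turn. Orbits from $\cP^-$ pass $s=0$ and $s=1$ with $z_1>0$.

\subsection{The burst}

\begin{lemma}\label{lem:burst}
The orbit of a state of level $\ell$ arrives at $s=1$ with $H=\ell+\pi+o(1)$ and $x=o(1)$, and on the way $u\le C/\ell$. There is a smooth germ $g_Y$ with $g_Y(0)=0$ such that orbits from $\cP^-$ arrive with
\[
x_1=g_Y(\eps)+O\big(e^{-1/(4\eps^2)}\big),
\]
where $\eps$ is evaluated at the point of arrival.
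\end{lemma}

\begin{proof}
\textbf{First estimates.} On this arc $s\ge3$ or $s\le1$. As long as $|x|\le\frac14$ we have $F\ge\frac12$ and $\Gamma\le4u^{20}$. By \eqref{eq:Hprime} and \eqref{eq:idle}, both $H'$ and $x'$ are then $O(u^{19})/(1+s^2)$. Furthermore \eqref{eq:H} gives $u\le C/H$, and $H$ jumps by $\pi$ when $s$ passes from $+\infty$ to $-\infty$. Hence $|x|\le\frac14$ persists, and the first statement follows.

\textbf{A regular system.} Let $z_1>0$ and $r=\sqrt u$. Near $(s,r,x)=0$ the coordinates $z,w$ are smooth functions of $(s,r,x)$, and $D/(u+\sigma^2)$ is a power of $r$ times a smooth non-vanishing function. Multiply $X_t+Y$ by $(u+\sigma^2)/((1+s^2)u^MD)$. For large $K$ and $M$ the result is
\[
\dot s=u+\sigma^2+r^{20}A_1,\qquad
\dot u=-u\Big(2s+\frac{\sigma^2}{1+s^2}\Big)+r^{20}A_2,\qquad
\dot x=r^{20}A_3 .
\]
Here and below the $A_i$ are smooth in $(s,r,x)$ near $0$. Introduce $v=s/\sqrt\sigma\in(-1,1)$, so that $u=\sigma(1-v^2)$. Then
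\[
\dot v=\frac{u\dot s-\frac12s\dot u}{\sigma^{3/2}}=\frac{uB}{\sqrt\sigma},\qquad
B=1+\sigma+\frac{s\sigma}{2(1+s^2)}+r^{16}(1-v^2)A_4,\qquad
\dot H=\frac{r^{18}A_5}{\sigma^2},
\]
and consequently
\begin{equation}\label{eq:dv}
\frac{d\eps}{dv}=-\frac{\eps^3}{2(1+\eps^2)}\,\frac{r^{16}A_5}{\sigma^{3/2}B},\qquad
\frac{dx}{dv}=\frac{r^{18}\sqrt\sigma\,A_3}{B}.
\end{equation}

For fixed $v$ the function $H$ is strictly decreasing in $\sigma$, so $\sigma$ is determined by $v$ and $\eps$. Write $\sqrt\sigma=\eps\rho$ and $\zeta=\eps^2\log(1-v^2)$. Equation \eqref{eq:H} becomes
\[
\rho^{-2}-2\eps^2\log\rho-\eps^2\arctan(\eps\rho v)=1+\zeta .
\]
By the implicit function theorem $\rho=(1+\zeta)^{-1/2}+O(\eps^2)$ is a smooth function of $(v,\eps,\zeta)$ for $|v|\le1$, $-\frac34\le\zeta\le0$ and small $|\eps|$. We have $s=\eps\rho v$ and $r=\eps\rho\sqrt{1-v^2}$.

Multiply the right hand sides of \eqref{eq:dv} by a smooth cut-off $\chi(\zeta)\in[0,1]$, equal to $1$ for $\zeta\ge-\frac12$ and to $0$ for $\zeta\le-\frac23$. We obtain a system
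\begin{equation}\label{eq:cut}
\frac{d(\eps,x)}{dv}=\eps^2(1-v^2)\,Z\big(v,\sqrt{1-v^2},\eps^2\log(1-v^2),\eps,x\big)
\end{equation}
where $Z$ is smooth with bounded derivatives. Differentiation in $\eps$ only produces powers of $\log(1-v^2)$, and the factor $1-v^2$ absorbs them. So all derivatives of the right hand side in $(\eps,x)$ are continuous on the closed interval $-1\le v\le1$.

The transition map of \eqref{eq:cut} from $v=-1$ to $v=1$ is therefore smooth near $0$, and it equals the identity up to $O(\eps^2)$. It maps the axis $x=0$ to the graph of a smooth function of $\eps$. We define $g_Y$ as the first component of this function.

\textbf{Comparison with the orbit.} Let $\eps$ be the value on arrival and define $v_0>0$ by $1-v_0^2=e^{-1/(3\eps^2)}$. On $|v|\le v_0$ we have $\zeta\ge-\frac12$ and $\dot v>0$. So the orbit crosses this region once, and there it solves \eqref{eq:cut}.

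On the rest of the arc $|s|\le1$ we have $u\le2(1-v_0^2)$. Hence $(\eps,x)$ varies there by $O(1-v_0^2)$, and so does any solution of \eqref{eq:cut} on $v_0\le|v|\le1$. Finally $x=O(u)=O(e^{-1/\eps^2})$ at $s=-1$. Since \eqref{eq:cut} is uniformly Lipschitz, the lemma follows.
\end{proof}

We next show that all germs needed in lemma \ref{lem:test} can be produced by higher order terms.

\begin{lemma}\label{lem:realize}
Fix $t$.
\begin{enumerate}\itemsep0pt
\item For each $y\in\R$ there is a polynomial $Y$ with zero $k$-jet and $g_Y=y\eps^{m_0}+O(\eps^{m_0+1})$.
\item For each smooth $g=O(\eps^{m_0})$ there is a smooth $Y$ with zero $k$-jet and $g_Y(\eps_j)=g(\eps_j)$ for all large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $Y=0$ the factor $\mu$ gives $A_3=O(s^{2M})+O(|x|)$. Since $s=O(\eps)$ on the support of $\chi$, Gronwall's inequality shows that $g_Y=O(\eps^{m_0})$ in this case.

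We use perturbations $Y=u^{M+13}D\,\psi(z)\,\partial/\partial w_1$ with $\psi=O(|z|^{m_0-1})$. Their $k$-jet vanishes because $4M-1>k$. Their only effect on \eqref{eq:cut} is to add
\begin{equation}\label{eq:added}
\psi\,\chi(\zeta)\,\frac{\eps\rho}{(1+s^2)B}\Big(1+\frac{\sigma}{1-v^2}\Big)
\end{equation}
to $dx_1/dv$. For $\psi=bz_1^{m-1}$ with $m\ge m_0$ this is $b\,\eps^m\big((1-v^2)^{(m-1)/2}+O(\eps)\big)$.

The right hand side of \eqref{eq:cut} has Lipschitz constant $O(\eps)$. Adding $bz_1^{m-1}$ to $\psi$ therefore changes $g_Y$ by
\[
b\,\eps^m\int_{-1}^1(1-v^2)^{(m-1)/2}\,dv+O(\eps^{m+1}),
\]
and adding a function which is $O(z_1^m)$ changes it by $O(\eps^{m+1})$. This proves a). Choosing the Taylor coefficients of $\psi(z_1)$ successively and using Borel's lemma, we can also make $g-g_Y$ flat.

It remains to correct the values at the points $\eps_j$. Let $\chi_0\ge0$ be smooth, supported in $[-\frac12,\frac12]$ and equal to $1$ near $0$. Regard $\eps$ and $v$ as functions of $z$. Put $\psi_j=\chi_0(\log(\eps/\eps_j))\chi_0(v)$ for $z_1>0$, and $\psi_j=0$ otherwise. The supports are disjoint. On the $j$-th support $|z|$ is comparable to $\eps_j$, and each derivative of $\psi_j$ is bounded by a power of $1/\eps_j$.

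The solution of \eqref{eq:cut} which defines $g_Y(\eps_j)$ has $\eps=\eps_j+O(\eps_j^2)$ throughout, so it meets only the $j$-th support. By \eqref{eq:added}, adding $\eta_j\psi_j$ to $\psi$ changes $g_Y(\eps_j)$ by $\eta_j\eps_j(\int\chi_0+o(1))$, uniformly for $|\eta_j|\le\eps_j$. The change is continuous in $\eta_j$. Hence for large $j$ it equals $g(\eps_j)-g_Y(\eps_j)$ for some $\eta_j$, and these $\eta_j$ decrease faster than every power of $\eps_j$. Then $\sum\eta_j\psi_j$ is smooth and flat at $0$, and adding it to $\psi$ proves b).
\end{proof}

\subsection{The pulses, the gate and the reset}
We continue the orbit of a state beyond $s=1$. Let $u_1$, $\bar x_1$ and $T$ be the values of $u$, $x_1$ and $1/(2z_1)$ at $s=1$. Put $s_1=1+2Ru_1^{50}$, and let $F_1$ be the value of $F$ at $s=s_1$. It depends continuously on the state.

\begin{lemma}\label{lem:pulse}
We have $F_1=F_0(\bar x_1,T)+O(u_1^{30})$. At $s=s_1$ we have $x_2=O(u_1^{-10})$, and the other components of $x$ are bounded.
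\end{lemma}

\begin{proof}
On $1\le s\le\frac32$ we have $h'=O(1)$, whatever the value of $\Gamma$. So on $[1,s_1]$ the quantities $u$, $z_1$ and $\mu$ are constant up to relative errors $O(u_1^{50})$. Note that $\mu(1)=1$.

The variable $\eta=(s-c_i)/u^{150}$ satisfies $\eta'=u^{-150}(1+O(u^{50}))$ there. Hence
\[
\kappa_i\,ds=(1+O(u^{50}))\,\frac{d\eta}{\pi(1+\eta^2)}.
\]
Divide $[1,s_1]$ into $R$ equal intervals. On the $i$-th one $\mu\kappa_i$ has integral $1+O(u^{50})$, and all other kernels are $O(u^{50})$.

The linear terms in $x'$ do not increase $|x|$, so $|x|=O(u^{-10})$ and $V_i(x)=O(u^{-20})$. Freezing the coefficients of $V_i$ at $s=1$ changes $V_i(x)$ by $O(u^{30})$. As the frozen flow does not increase distances, passage through the $i$-th interval is its time one map up to $O(u^{30})$. Now use \eqref{eq:comp}.
\end{proof}

\begin{lemma}\label{lem:gate}
\leavevmode
\begin{enumerate}\itemsep0pt
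\item Any orbit in the cone which crosses $s=\frac32$ with a large value $h_0$ of $h$ arrives at a state of level at least $\log h_0-C$. On the way $u\le C/h_0$.
\item If the orbit of a state has $|F_1|\ge u_1$, then $H$ changes by $o(1)$ between $s=1$ and $s=3$.
\item If it has $F_1=0$, then it arrives at a state of level at most $2\log\log(1/u_1)+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\theta=2-s$.

a) For $0\le\theta\le\frac12$ we have $u'\le Cu+\min(\theta,u/\theta^3)$. The second term in the minimum gives $u\le Ce^{-h_0/2}$ for $\theta\ge h_0^{-1/2}$. The first then gives $u\le C/h_0$ up to $s=2$.

Let $s_*$ be the first point where $\theta=u^{50}$, and let $u_*$ be the value of $u$ there. On $I=[s_*,2+u_*^{50}]$ we have $|u'|\le Cu+u_*^{50}$. Therefore $u=u_*(1+O(u_*^{50}))$ on $I$, and $\int_I\kappa_0\,ds\ge\frac12$. For $\frac32\le s\le3$ we have
\[
|x|'\le-\kappa_0|x|/u+O(u^{30}),
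\]
and $|x|\le u^{-13}$ in the cone. Thus $x=O(u_*^{30})$ at the end of $I$.

After that, $\Gamma\le4u^{20}$ and $h'-f=O(u^{19})$ as long as $|x|\le\frac14$. So up to $s=3$ the value of $u$ remains comparable to $u_*$, and $x=O(u_*^{30})$. This proves a), and shows that the level of arrival is $\log(1/u_*)+O(1)$.

For b) and c) note that $|s-c_i|\ge\frac12u^{50}$ on $[s_1,s_*]$ for all $i$, so that \eqref{eq:idle} is available.

b) As long as $|F|\ge\frac12u_1$ and $u$ is comparable to $u_1$, we have $\Gamma=O(u^{18})$ and $h'-f=O(u^{17})$. By \eqref{eq:idle} and lemma \ref{lem:pulse}, also $F'=O(u^{30})$. Hence both conditions persist on $[s_1,s_*]$. By \eqref{eq:Hprime}, $H$ changes by $o(1)$ on this interval and after $I$. On $[1,s_1]$ and on $I$, both $s$ and $h$ change by $o(1)$.

c) Since $F_1=0$, the whole vector $x$ is bounded at $s_1$. For $1\le s\le2$ we have $h'\le C$, so $u(\tilde s)\le Cu(s)$ whenever $1\le\tilde s\le s\le2$. By \eqref{eq:idle} we get $F=O(u^{30})$, and hence $\Gamma\ge\frac12$, throughout $[s_1,s_*]$. Therefore
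\[
0\le\log\frac1{u_*}\le\log\frac1{u_1}+C-\frac12\int_{u_*^{50}}^{1/2}\frac{\theta\,d\theta}{\theta^4+Cu_*}\le\log\frac1{u_1}+C-\frac c{\sqrt{u_*}} .
\]
So $u_*\ge c/\log^2(1/u_1)$, which gives c).
\end{proof}

\subsection{Open and closed levels}
Half a turn defines a continuous map $P$ on the states of large level, which interchanges $\cP^+$ and $\cP^-$. Call an index $j$ \emph{open} if $\iota E_j(t,g_Y(\eps_j))\ge e^{-1/\eps_j}$, and \emph{closed} if $\iota E_j(t,g_Y(\eps_j))\le-e^{-1/\eps_j}$. Let $I_j=[H_j-4,H_j+4]$.

\begin{proposition}\label{pro:return}
For states $p$ of large level and for large $j$ the following holds.
\begin{enumerate}\itemsep0pt
\item $\ell(Pp)\ge\log\ell(p)-C$, and $u\le C/\ell(p)$ between $p$ and $Pp$.
\item Suppose that $p\in\cP^+$, or that $|\ell(p)-H_i|\ge4$ for every index $i$ which is not closed. Then $\ell(p)+3\le\ell(Pp)\le\ell(p)+4$.
\item If $j$ is open and $\gamma$ is a path in $\cP^-$ with $\ell(\gamma)=I_j$, then $\ell(P^2\gamma)\supset I_{j-1}\cup I_j$.
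\end{enumerate}
\end{proposition}

\begin{proof}
Part a) follows from lemmas \ref{lem:burst} and \ref{lem:gate}a).

By lemmas \ref{lem:store} and \ref{lem:pulse} we have $F_1\le-1$, unless $|T-T_i|\le T_i^{-9}$ for some $i$. In that case $p\in\cP^-$ and $\ell(p)=H_i-\pi+o(1)$. Moreover $\eps-\eps_i$, $1/T_i$ and $u_1$ are then $O(e^{-1/(2\eps_i^2)})$. So lemmas \ref{lem:store}b) and \ref{lem:burst} give
\begin{equation}\label{eq:F1}
F_1=\iota E_i(t,g_Y(\eps_i))-\Lambda(T)+O\big(e^{-1/(5\eps_i^2)}\big).
\end{equation}
If $i$ is closed this is less than $-u_1$. Now b) follows from lemmas \ref{lem:burst} and \ref{lem:gate}b).

In c), the value of $H$ at $s=1$ is $\ell+\pi+o(1)$, so some point of $\gamma$ has $T=T_j$. There $F_1>0$, by \eqref{eq:F1} and $\Lambda(T_j)=O(1/T_j)$. At a point $p'\in\gamma$ of level $H_j+4$ we have $F_1\le-1$. Hence $F_1=0$ at some $p\in\gamma$. Lemma \ref{lem:gate}c), part b) and \eqref{eq:levels} give
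\[
\ell(P^2p)\le2\log H_j+C\le H_{j-1}-4 .
\]
Since $\ell(P^2p')\ge H_j+4$ by b), and $P^2\gamma$ is connected, c) follows.
\end{proof}

\section{Stability on the line of jets}\label{sec:stab}
The stability of $X_t+Y$ can now be read off from the open and closed indices.

\begin{proposition}\label{pro:stab}
The origin is
\begin{enumerate}\itemsep0pt
\item Lyapunov stable, if infinitely many indices are closed;
\item asymptotically stable, if all large indices are closed;
\item not asymptotically stable, if infinitely many indices are open;
\item Lyapunov unstable, if all large indices are open.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider a non-stationary orbit starting near the origin. By lemma \ref{lem:cone}a) its norm decreases until it enters the cone, and it tends to the origin if it never enters. If it enters, it reaches a state within one turn, by lemmas \ref{lem:cone}c) and \ref{lem:gate}a). As the initial point tends to the origin, so does this whole initial arc. For a) and b) it therefore suffices to consider states of large level.

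a) Let $j$ be large and closed. We claim that $P$ preserves the set $\{\ell\ge H_j/5\}$. By \eqref{eq:levels} the intervals $I_i$ with $i<j$ lie below $H_j/5$. So for $p$ in this set either proposition \ref{pro:return}b) applies, or $\ell(p)\ge H_{j+1}-4$. In the second case
\[
\ell(Pp)\ge\log(H_{j+1}-4)-C\ge H_j/5 .
\]
Orbits starting in this set satisfy $|w|^2\le u\le C/H_j$ forever. As $j$ can be taken arbitrarily large, the origin is stable.

b) By proposition \ref{pro:return}b) the level tends to infinity under iteration. By proposition \ref{pro:return}a) the orbit tends to the origin. Stability holds by a).

c) Let $j$ be large and open, and take a path $\gamma\subset\cP^-$ with $\ell(\gamma)=I_j$. By proposition \ref{pro:return}c), $P^2\gamma$ contains another such path. Hence the nested compact sets
\[
\{p\in\gamma\mid\ell(P^{2i}p)\in I_j\text{ for }0\le i\le m\},\qquad m\ge0,
\]
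are non-empty. The orbit of a point in their intersection does not tend to the origin. There are such points arbitrarily close to the origin.

d) Fix a large $j_0$, let $j>j_0$, and take a path $\gamma\subset\cP^-$ with $\ell(\gamma)=I_j$. Applying proposition \ref{pro:return}c) to subpaths, $j-j_0$ times, we find an orbit which starts on $\gamma$ and reaches a level in $I_{j_0}$. As $j\to\infty$ its initial point tends to the origin.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:dense}]
Take $\iota=1$, $y_{5j}=1$ and all other $y_{\nu j}=0$. For every $Y$ we then have
\[
E_j(t,g_Y(\eps_j))=\sin(2\pi tT_j)+o(1).
\]
Each $T_j$ is a power of $4$, so $T_j\equiv1\pmod3$. For large $j$ the sine therefore equals $\sqrt3/2$ if $t\in\frac13+\Z[\frac12]$, and $-\sqrt3/2$ if $t\in\frac23+\Z[\frac12]$. All large indices are open in the first case and closed in the second. Apply proposition \ref{pro:stab}.
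\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
The number $m_0$ and the sequence $\eps_j$ do not depend on the data. So we may construct $X_t$ from the sequences of lemma \ref{lem:test}.

Take $\iota=1$. By proposition \ref{pro:stab}, $X_t+Y$ is stable if $g_Y$ is caught at $t$, and unstable if $g_Y$ is free at $t$. Parts a) and b) of lemma \ref{lem:test} give $X_t\in\Sigma^s$ for $t\in S$ and $X_t\in\Sigma^u$ for $t\in U$. If $t\notin S$, lemmas \ref{lem:test}c) and \ref{lem:realize}b) provide an unstable germ with jet $X_t$. If $t\notin U$, lemmas \ref{lem:test}d) and \ref{lem:realize}a) provide a stable polynomial germ with this jet. This proves a).

For $\iota=-1$, the field $X_t+Y$ is asymptotically stable if $g_Y$ is free at $t$, and not asymptotically stable if $g_Y$ is caught at $t$. The same argument proves b).
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:char}]
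Taking $G=\R$ and $U=\emptyset$, or $G=S=\emptyset$, in theorem \ref{thm:main} shows that every coanalytic set is a trace of $\Sigma$. A non-Borel choice shows that $\Sigma$ is not Borel. The same follows for the neutral jets, whose trace in theorem \ref{thm:main}a) is $\R\setminus(S\cup U)$.

Conversely, consider the Polish space of smooth vector fields on $\R^n$ vanishing at $0$. Let $B_i$ be the closed ball of radius $1/i$. Stability means that for each $i$ there is $j$ such that all orbits from $B_j$ remain in $B_i$. Asymptotic stability means in addition that for some $j$ and each $i$ there is an integer $N$ such that all orbits from $B_j$ remain in $B_1$ and lie in $B_i$ after time $N$.

For fixed indices these are closed conditions, so both properties are Borel. The complement of $\Sigma$ is thus the image of a Borel set under the continuous map taking a vector field to its $k$-jet. Hence $\Sigma$ is coanalytic, and so are its traces.
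\end{proof}

\end{document}
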